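\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,tikz}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{rem}[theor]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\Bc{\mathcal{B}}
\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Nc{\mathcal{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dis}{\mathbf d}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{Permutation-Invariant Representations of Point Clouds:\\ Super-Polylogarithmic Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the symmetric group act on $n$-tuples of points of $\R^d$, $d\ge 2$, so that the quotient metric is the quadratic Wasserstein distance between point clouds. We prove that every invariant map into a Hilbert space has bi-Lipschitz distortion at least $\exp(c\sqrt{\log n})$. No assumption is made on the form of the map or on the dimension of the target. In particular, no permutation-invariant representation has polylogarithmic distortion, even for clouds in the plane. Bounds of the same form hold for maps into $L_p$ spaces and Schatten classes, $1\le p<\infty$, and for randomized sketches with an arbitrary decoder.
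\end{abstract}

\section{Introduction}

When data is defined only up to a symmetry, a common first step in a learning task is to replace each orbit by a Euclidean feature vector. Nearest neighbor search or clustering can then be run on the features, and the loss in accuracy is governed by the distortion of the feature map \cite{CIM}. Balan and Tsoukanis \cite{BT} proved that, for a finite group, a sorted coorbit embedding has finite distortion as soon as it separates orbits. Their theorem covers max filter banks \cite{CIMP} and extends the analysis of sorted projections in \cite{BHS}. It does not say how small the distortion can be made, by these maps or by others.

The main example for applications is the group $S_n$ relabeling the points of a cloud. On the line, sorting is an isometry. In higher dimension, sorted projections achieve distortion $O(n^2)$ and cannot beat the order $\sqrt n$ \cite{DWTLB}. That lower bound applies only to one family of maps.

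Much less is known about arbitrary maps. Andoni, Naor and Neiman \cite{ANN} embedded the square root of every finite metric into the quadratic Wasserstein space over $\R^3$. Consequently the optimal distortion is unbounded in $n$ for $d\ge3$; see \cite{CIM,BDMQV}. For the plane, Austin and Naor embedded the square root of the earth mover distance $W_1$, as reported in \cite{ANN}. The $L_1$ distortion of $W_1$ on a planar grid is unbounded \cite{NS}, and is now known to be exactly logarithmic \cite{GO,Ch,IT}. Both approaches therefore transfer an obstruction of logarithmic size. We know of no earlier lower bound that exceeds a power of $\log n$, and the analogy with $W_1$ left room for a polylogarithmic upper bound.

In this paper we show that no such upper bound exists. The obstruction comes from the quadratic cost. A dense row of points conducts mass almost for free, a fact already used in \cite{ANN}. We let such rows appear and disappear, so that they act as switches, and we assemble the switches into a series-parallel circuit. Each level of the circuit multiplies the distortion by a constant factor. As in \cite{KN,NS}, translations are analyzed by the Fourier transform. The plan of compounding a Fourier obstruction over many levels was suggested by the recent lower bound for edit distance \cite{OAI}, whose results are not used here.

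The rest of Section 1 fixes notation and states the results. Section 2 builds the circuit and treats Hilbert spaces. Section 3 passes to other normed spaces, and Section 4 treats randomized representations.

\subsection{Notation}

Write $[k]=\{1,\dots,k\}$. The group $S_n$ acts on $(\R^d)^n$ by permuting the points. An orbit is a multiset of $n$ points, which we call a \emph{cloud} and write as $X=\sum_i\delta_{x_i}$. The quotient space $\A_n(\R^d)=(\R^d)^n/S_n$ carries the metric
\[
\dis(X,Y)^2=\min_{\pi\in S_n}\sum_{i=1}^n\norm{x_i-y_{\pi(i)}}^2 .
\]
Thus $\dis/\sqrt n$ is the Wasserstein distance $W_2$ between the empirical measures. Adding the same points to two clouds does not increase their distance:
\[
\dis(X+Z,Y+Z)\le\dis(X,Y).
\]

We identify invariant maps on $(\R^d)^n$ with maps on $\A_n(\R^d)$. Such a map $\Psi$ into a normed space has \emph{Lipschitz bounds} $0<a\le b<\infty$ if
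\[
a\dis(X,Y)\le\norm{\Psi(X)-\Psi(Y)}\le b\dis(X,Y)\qquad\text{for all }X,Y .
\]
Its \emph{distortion} is the smallest possible ratio $b/a$. Below, $c$, $C$ and $n_0$ are positive absolute constants that may change from line to line; a subscript such as $c_A$ indicates dependence on a parameter. For $T>0$, $|y|_T$ is the distance from $y\in\R$ to $T\Z$.

\subsection{Main results}

\begin{theor}\label{main}
Let $d\ge2$ and $n\ge n_0$. If a map from $\A_n(\R^d)$ into a Hilbert space has Lipschitz bounds $a\le b$, then
\[
\frac ba\ \ge\ \exp\big(c\sqrt{\log n}\big).
\]
\end{theor}

The same holds for a large class of other norms.

\begin{theor}\label{banach}
Let $\Bc$ be a Banach space, $0<\alpha\le1$ and $A\ge1$. Suppose there is a map $m$ from the closed unit ball of $\Bc$ into a Hilbert space such that, for all $x,y$ in this ball,
\begin{equation}\label{holder}
\norm{m(x)-m(y)}\le A\norm{x-y}^\alpha,\qquad \norm{x-y}\le A\norm{m(x)-m(y)}^\alpha .
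\end{equation}
Then for $d\ge2$ and $n\ge n_0$, every bi-Lipschitz map $\A_n(\R^d)\to\Bc$ has distortion at least $c_A\exp(c\alpha^2\sqrt{\log n})$.
\end{theor}

\begin{cor}\label{lp}
Let $1\le p<\infty$, $d\ge2$ and $n\ge n_0$. Every bi-Lipschitz map from $\A_n(\R^d)$ into $L_p$, or into the Schatten $p$-class, has distortion at least $c_p\exp(c_p\sqrt{\log n})$.
\end{cor}

Finally, we allow the features to be random and to be compared by any rule. An \emph{$s$-bit sketch with approximation $D>1$} is a random pair of maps
\[
\Phi:\A_n(\R^d)\to\{0,1\}^s,\qquad \Delta:\{0,1\}^s\times\{0,1\}^s\to\{\text{near},\text{far}\},
\]
with the following property. For fixed $X,Y$, the answer $\Delta(\Phi(X),\Phi(Y))$ is ``near'' with probability at least $2/3$ if $\dis(X,Y)\le1$, and is ``far'' with probability at least $2/3$ if $\dis(X,Y)\ge D$.

\begin{theor}\label{sketch}
For $d\ge2$ and $n\ge n_0$, every $s$-bit sketch of $\A_n(\R^d)$ with approximation $D$ satisfies $D\sqrt s\ge\exp(c\sqrt{\log n})$.
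\end{theor}

\begin{rem}
Sketches of constant size and constant approximation were ruled out for $d=3$ in \cite{ANNs}. Theorem \ref{sketch} shows that the two parameters cannot both be polylogarithmic, already for $d=2$.
\end{rem}

\begin{rem}
We do not prove a matching upper bound, and we make no attempt to optimize the constants.
\end{rem}

\section{Distortion of Euclidean embeddings}

Since $\A_n(\R^2)$ is isometrically contained in $\A_n(\R^d)$, we work in the plane and write $\A_n=\A_n(\R^2)$. All three theorems follow from the next statement.

\begin{prop}\label{core}
Let $J$ be a sufficiently large integer and put $\eta=e^{-J/50}$. There are positive integers $n_J,T\le2^{C_0J^2}$, where $C_0$ is an absolute constant, a rectangle $Q\subset\R^2$, points $p_-,p_+\in Q$, and a random cloud $X\in\A_{n_J}$ with the following properties. The cloud $X$ takes finitely many values, lies in $Q$, and has at least $2^JT$ points at $p_-$. Moreover, with
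\[
\sigma=T(\delta_{p_+}-\delta_{p_-}),\qquad R^2=3^JT,
\]
we have:
\begin{enumerate}
\item[(a)] $\dis(X+Z,X+\sigma+Z)\ge R$ for every multiset $Z$ supported on $\{p_-,p_+\}$;
\item[(b)] $\dis(X,X+k\sigma)^2\le2kR^2$ for all integers $1\le k\le2^J$;
\item[(c)] for every $1$-Lipschitz map $F$ from $\A_{n_J}$ into a Hilbert space,
\[
\E\min\big(\norm{F(X+\sigma)-F(X)},R\big)\le\eta R .
\]
\end{enumerate}
\end{prop}

Given a large $n$, we always apply the proposition with $J=\lfloor\sqrt{(\log_2n)/(2C_0)}\rfloor$. Then
\begin{equation}\label{choice}
n_J,\,T\le\sqrt n,\qquad 2500\cdot2^J\le\sqrt n,\qquad \eta^{-1}\ge\exp\big(c\sqrt{\log n}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Psi$ have Lipschitz bounds $a\le b$. Put $Z=(n-n_J)\delta_{p_-}$ and $F(Y)=\Psi(Y+Z)/b$. By (c), some value of $X$ satisfies $\norm{F(X+\sigma)-F(X)}\le\eta R$. By (a), this norm is at least $aR/b$. Hence $b/a\ge\eta^{-1}$.
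\end{proof}

The next two subsections prove Proposition \ref{core}.

\subsection{Geometric analysis of circuits}

\subsubsection{Construction}

Fix the parameters
\[
\eps=2^{-8J},\qquad \kappa=2^{25}/\eps,\qquad N=\kappa^{52},\qquad T_j=4N\kappa^j,\qquad M_j=16^JT_j,
\]
for $0\le j\le J$, and set $T=T_J$.

\emph{Blocks.} A block of level $0$ is a unit square. A block $\beta$ of level $j\ge1$ is a rectangle of height $4^j$ and width
\[
W_j=NW_{j-1}+(N-1)3^j,\qquad W_0=1 .
\]
It contains $N$ columns of width $W_{j-1}$, separated by empty strips of width $3^j$. Column $i$ is a stack of four blocks $\beta(i,1),\dots,\beta(i,4)$ of level $j-1$, called children of $\beta$. We start from the block $Q=[0,W]\times[0,4^J]$ of level $J$, where $W=W_J$. From now on, a block means $Q$ or one of its descendants. All corners have integer coordinates.

\emph{Conductors.} A conductor is a connected component of the union of the horizontal sides of all blocks. It is a horizontal segment of length at most $W$. Let $\Cc$ be the set of conductors, and let $p_\gamma$ be the left endpoint of $\gamma\in\Cc$. The top and the bottom of a block $\beta$ lie in conductors $\beta^+$ and $\beta^-$. Define $\partial_\beta=\mathbf e_{\beta^+}-\mathbf e_{\beta^-}\in\Z^{\Cc}$, where $\mathbf e_\gamma$ are the standard basis vectors. In each column,
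\begin{equation}\label{column}
\sum_{e=1}^4\partial_{\beta(i,e)}=\partial_\beta .
\end{equation}
Put $p_-=p_{Q^-}=(0,0)$ and $p_+=p_{Q^+}=(0,4^J)$.

\emph{Switches.} A setting $u$ assigns a value $u_{\beta,i}\in[4]$ to every column $i$ of every block $\beta$ of positive level. The child $\beta(i,u_{\beta,i})$ is called \emph{shorted}; see Figure \ref{fig}. Every block of level $j<J$ has a \emph{wire} of $M_j$ points. If the block is shorted, these points lie on its left side, at heights $l\,4^j/M_j$ above its bottom, $0\le l<M_j$. Otherwise they all lie at its lower left corner.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.75]
\foreach \x/\e in {0/1,3/3,6/0,9/2}{
 \fill[gray!25] (\x,\e) rectangle (\x+2,\e+1);
 \draw[dotted] (\x,0) rectangle (\x+2,4);
 \foreach \y in {1,2,3}{\draw[thick] (\x,\y)--(\x+2,\y);}
 \draw[line width=2.5pt] (\x,\e)--(\x,\e+1);}
\draw[thick] (0,0)--(11,0) node[right]{$\beta^-$};
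\draw[thick] (0,4)--(11,4) node[right]{$\beta^+$};
\end{tikzpicture}
\caption{A block. In each column one child (shaded) is shorted by its wire.}
\label{fig}
\end{figure}

\emph{Clouds.} Let $B=2T(W+R^2)$. Since $W\ge N$,
\begin{equation}\label{B}
\frac{2W}B\le\frac1T,\qquad \frac{2R^2}B\le\frac1T,\qquad B\ge\max\big(N,\ T_0\kappa^{50},\ 2^JT\big).
\end{equation}
A \emph{site} is a point of a conductor whose abscissa lies in $B^{-1}\Z$. For a setting $u$ and a vector $q\in\{0,\dots,B-1\}^{\Cc}$, the cloud $X(u,q)$ consists of
\begin{enumerate}
\item $B$ points at every site;
\item all the wires, placed according to $u$;
\item $q_\gamma$ more points at $p_\gamma$ for each $\gamma\in\Cc$, and $B|\Cc|-\sum_\gamma q_\gamma$ more points at the origin.
\end{enumerate}
The total number $n_J$ of points does not depend on $(u,q)$. There are at most $2(4N)^J$ blocks, $W\le(4N)^J$, and $N=2^{O(J)}$. Hence $n_J,T\le2^{C_0J^2}$. The random cloud in Proposition \ref{core} is $X=X(u,q)$, with $(u,q)$ uniformly distributed.

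\subsubsection{Upper bounds on distances}

Let $\beta$ have level $j+1$. Changing $u_{\beta,i}$ moves only two wires, and it moves each of their points by at most $4^j$. So if $u$ and $u'$ differ only in this coordinate,
\begin{equation}\label{flip}
\dis(X(u,q),X(u',q))^2\le2M_j16^j\le2T_j/\eps .
\end{equation}

Mass is transferred by \emph{relays}. Take distinct members $x_0,\dots,x_{l-1}$ of a cloud, whose positions may coincide, and take any point $x_l$ of the plane. Moving each $x_i$ to the position of $x_{i+1}$ adds $\delta_{x_l}-\delta_{x_0}$ to the cloud, at cost $\sum_i\norm{x_{i+1}-x_i}^2$. Relays that use disjoint sets of members can be run together, and the sum of their costs bounds the squared distance. Up to $B$ relays can pass through the same site. Travelling along one conductor through consecutive sites costs at most $W/B$.

\begin{lem}\label{cheap}
Suppose that $q$ and $q+h$ lie in $\{0,\dots,B-1\}^{\Cc}$.
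\begin{enumerate}
\item If $h=k\partial_\beta$, where $\beta$ has level $0$ and $1\le k\le B$, then $\dis(X(u,q),X(u,q+h))^2\le2k$.
\item If $h$ is the sum of $\partial_\beta$ over $k\le N$ distinct shorted blocks of level $j$, then \\ $\dis(X(u,q),X(u,q+h))^2\le2k/T_j$.
\end{enumerate}
\end{lem}

\begin{proof}
The entries of $h$ sum to zero, so it suffices to run one relay from $p_{\beta^-}$ to $p_{\beta^+}$ for each summand $\partial_\beta$. The relay follows $\beta^-$ to the lower left corner of $\beta$, crosses to the upper left corner, and then follows $\beta^+$. The two horizontal parts cost at most $2W/B\le1/T$. In the first case the crossing is one step of cost $1$. In the second case it runs along the wire and costs $16^j/M_j\le1/T_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}(b)]
We claim that a block of level $j$ can be crossed from bottom to top by any number $l\le\kappa T_j$ of relays with the following properties. They never move downward, no two of them use the same wire point, and each costs at most $2\cdot3^j-1$ apart from its horizontal steps.

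For $j=0$, each relay makes a single vertical step. For a block of level $j+1$, distribute the relays evenly among the columns. A column receives $l'\le\lceil\kappa T_{j+1}/N\rceil\le T_j$ of them. They cross the three children that are not shorted by the induction hypothesis. In the shorted child, each of the $l'$ relays uses the wire points whose indices lie in its own residue class modulo $l'$. Its steps there have length at most $l'4^j/M_j$ and total length $4^j$, so they cost at most $l'16^j/M_j\le1$. Since $3(2\cdot3^j-1)+1\le2\cdot3^{j+1}-1$, the claim follows.

Apply the claim to $Q$ with $l=kT\le B$, starting at $p_-$ and ending at $p_+$. Each relay follows at most $4^J+1$ conductors, at a total cost of at most $(4^J+1)W/B\le1$. Thus $\dis(X,X+k\sigma)^2\le kT\cdot2\cdot3^J$.
\end{proof}

\subsubsection{Lower bound on the distance}

Fix $u$. For a block $\beta$, let $\Sigma_\beta$ be the union of the horizontal sides of $\beta$ and of its descendants, together with the full rectangles of its shorted proper descendants.

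\begin{lem}\label{potential}
If $\beta$ has level $j$, there is a $1$-Lipschitz function $\phi_\beta:\Sigma_\beta\to\{0,1,\dots,3^j\}$ that equals $0$ on the bottom of $\beta$ and $3^j$ on its top.
\end{lem}

\begin{proof}
This is clear for $j=0$. Let $j\ge1$, and go up each column starting from the value $0$. On the shorted child keep the function constant. On each of the other three children use the function of that child, plus the value already reached. The pieces agree on common sides, and the final value is $3^j$. On the bottom and the top of $\beta$ use the prescribed values.

A segment joining two points of one column can be subdivided where it meets the common sides of the children. Hence the function is $1$-Lipschitz in each column. Points in different columns are at least $3^j$ apart. Finally, let $x$ lie on a horizontal side of $\beta$ and let $y\in\Sigma_\beta$. Sliding $x$ along its side to the abscissa of $y$ preserves its value and does not increase the distance. Afterwards the two points either lie in one column, or coincide, or are $4^j$ apart.
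\end{proof}

\begin{proof}[Proof of Proposition \ref{core}(a)]
Both clouds are supported in $\Sigma_Q$. Since $\phi=\phi_Q$ is integer valued,
\[
\phi(y)-\phi(x)\le|\phi(y)-\phi(x)|^2\le\norm{y-x}^2\qquad(x,y\in\Sigma_Q).
\]
Summing over any matching shows that its cost is at least $T(\phi(p_+)-\phi(p_-))=R^2$.
\end{proof}

\subsection{Contraction under Lipschitz maps}

We have seen that the cost of carrying a point across a block grows by a factor $3$ per level. We now show that the cost seen by a Hilbert-valued Lipschitz map grows by a factor of at most $20/7$. The outline is as follows.
\begin{itemize}
\item We take the Fourier transform in $q$. A frequency is a potential on the conductors. Its drop $t$ across a block splits into four drops in each column.
\item Pushing one point through the shorted child of every column is cheap. So the drop across the shorted child must be close to zero on average over the columns.
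\item Changing a switch is also cheap. So in a typical column the shorted child is nearly uniform, and its mean drop is $t/4$. A few columns must compensate with large negative drops, and this raises the average sum of the absolute drops in a column from $t$ to about $3t/2$.
\end{itemize}
After error terms the factor $3/2$ becomes $7/5$, and $4/(7/5)=20/7$.

\subsubsection{An inequality for one block}

Drops are measured by the following truncation of the absolute value:
\[
w(r)=\tfrac1{50}\,\big|\{l\in[50]:r\ge\kappa^{-l}\}\big|,\qquad \omega(y)=w(|y|)\min(|y|,1).
\]
The weight $w$ is nondecreasing, vanishes below $\kappa^{-50}$, and equals $1$ from $1/\kappa$ on. Directly from the definition, for $r\ge0$,
\begin{gather}
w(r/\kappa)\ge w(r)-\tfrac1{50},\qquad \omega(r)\ge\min(r,1)-1/\kappa,\label{w1}\\
\min(r,1)^2\le50\min(r,1)\,\omega(r)+\kappa^{-100}.\label{w2}
\end{gather}

\begin{lem}\label{oneblock}
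Let $P\ge4N$. Let $t$ and $y_{i,e}$, for $i\in[N]$ and $e\in[4]$, be numbers in $[-P/2,P/2]$ such that $\sum_ey_{i,e}\equiv t\pmod P$ for every $i$. Let $v$ be uniform in $[4]^N$, and let $\psi(v)$ take values in a complex Hilbert space, with $\E\norm\psi^2=1$. Put
\[
I_i=\E\norm{\psi-\E_i\psi}^2,\qquad
U(v)=\frac1N\Big(\sum_iy_{i,v_i}^2+\Big|\sum_iy_{i,v_i}\Big|_P^2\Big),
\]
where $\E_i$ averages over $v_i$. Then
\begin{equation}\label{key}
\frac75\cdot\frac{\omega(\kappa t)}\kappa\ \le\ \frac1N\sum_{i,e}\omega(y_{i,e})+\frac\eps N\sum_iI_i+\E\big[U\norm\psi^2\big].
\end{equation}
\end{lem}

\begin{proof}
Changing all signs if necessary, assume $t\ge0$. We may also assume $t\ge\kappa^{-51}$, because otherwise the left side vanishes. Write $\Omega_i=\sum_e\omega(y_{i,e})$. Let $z_{i,e}$ be the point of $[-1,1]$ nearest to $y_{i,e}$.

Suppose first that $t\ge2/\kappa$. The congruence gives $\sum_e|y_{i,e}|\ge t$, so $\sum_e|z_{i,e}|\ge2/\kappa$. Entries of modulus at least $\kappa^{-2}$ have weight at least $49/50$. Therefore
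\[
\Omega_i\ge\frac{49}{50}\Big(\frac2\kappa-\frac4{\kappa^2}\Big)\ge\frac7{5\kappa}
\]
for every $i$, and \eqref{key} follows since $\omega\le1$.

From now on $\kappa^{-51}\le t<2/\kappa$. Put
\[
w_0=w(\kappa t),\qquad r_i=\max_e|z_{i,e}|,\qquad m_i=\E\big[z_{i,v_i}\norm\psi^2\big],\qquad \theta=\frac\eps{40000}>\frac{800}\kappa .
\]

\emph{Claim 1.} For every $i$,
\begin{equation}\label{claim1}
\tfrac{51}{50}\,\Omega_i+\eps I_i+2m_i\ge\big(w_0+0.46-5/\kappa\big)\,t .
\end{equation}

\emph{Case 1: $r_i>\theta$.} Choose $e_0$ with $|z_{i,e_0}|=r_i$. The congruence gives $|y_{i,e_0}|\le t+\sum_{e\ne e_0}|y_{i,e}|$. Since $\min(\cdot,1)$ is nondecreasing and subadditive, it follows that $\sum_e|z_{i,e}|\ge2r_i-t$. By \eqref{w1}, $\Omega_i\ge2r_i-6/\kappa$. We also have $m_i\ge-r_i$ and $\Omega_i\ge r_i>800/\kappa$. Thus the left side of \eqref{claim1} is at least $16/\kappa-6/\kappa\ge5t$, which is enough.

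\emph{Case 2: $r_i\le\theta$.} Now $z_{i,e}=y_{i,e}$, and the congruence is an equality $\sum_ey_{i,e}=t$. By \eqref{w1}, entries of modulus at least $t/\kappa$ have weight at least $w_0-2/50$. Their moduli sum to at least $t-4t/\kappa$. Hence
\begin{equation}\label{quiet}
\Omega_i\ge(w_0-0.04-4/\kappa)\,t .
\end{equation}
The function $g(v)=y_{i,v_i}-t/4$ satisfies $\E_ig=0$ and $|g|\le2r_i$. As $\E_i\psi$ does not depend on $v_i$, the Cauchy--Schwarz inequality gives
\[
\Big|m_i-\frac t4\Big|=\Big|\E\big[g\,\big(\norm\psi^2-\norm{\E_i\psi}^2\big)\big]\Big|
\le2r_i\,\E\big[\norm{\psi-\E_i\psi}\,\norm{\psi+\E_i\psi}\big]\le4r_i\sqrt{I_i}.
\]
Consequently $2m_i+\eps I_i\ge t/2-16r_i^2/\eps$. By \eqref{w2},
\[
\frac{16r_i^2}\eps\le\frac{800\,\theta}\eps\,\Omega_i+\frac{16}\eps\kappa^{-100}\le\frac{\Omega_i}{50}+\frac t\kappa .
\]
Together with \eqref{quiet}, this proves Claim 1.

\emph{Claim 2.} For every $v$ we have $\frac2N\sum_iz_{i,v_i}\le U(v)+\frac1N$.

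Let $S=\sum_iy_{i,v_i}$. If $|S|\le P/2$, then $|S|_P=|S|$, and the claim follows from the inequalities $z_{i,e}\le y_{i,e}+y_{i,e}^2/4$ and $2S\le S^2+1$. If $|S|>P/2$, then
\[
U(v)\ge\frac1N\sum_iy_{i,v_i}^2\ge(S/N)^2\ge4,
\]
while the left side of the claim is at most $2$.

Multiply Claim 2 by $\norm\psi^2$ and take expectations. Since $1/N\le t/\kappa$, we get $\frac2N\sum_im_i\le\E[U\norm\psi^2]+t/\kappa$. Now average \eqref{claim1} over $i$. It follows that the right side of \eqref{key} is at least
\[
\tfrac{50}{51}\,(w_0+0.46-6/\kappa)\,t\ \ge\ \tfrac{50}{51}\cdot1.45\,w_0t\ \ge\ \tfrac75\,w_0t .
\]
Finally, $w_0t\ge\omega(\kappa t)/\kappa$.
\end{proof}

\subsubsection{Iteration over the levels}

Let $F$ be as in Proposition \ref{core}(c). The Gaussian kernel on a Hilbert space is positive definite \cite{Sch}. So there is a map $\tilde F$ into a real Hilbert space with
\[
\langle\tilde F(Y),\tilde F(Y')\rangle=\tfrac12R^2\exp\big(-\norm{F(Y)-F(Y')}^2/R^2\big).
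\]
It satisfies $\norm{\tilde F}^2=R^2/2$ and
\begin{equation}\label{gauss}
\tfrac12\min\big(\norm{F(Y)-F(Y')},R\big)^2\le\norm{\tilde F(Y)-\tilde F(Y')}^2\le\min\big(\dis(Y,Y'),R\big)^2 .
\end{equation}
Put $f(u,q)=\tilde F(X(u,q))$, and extend $f$ to be $B$-periodic in each coordinate of $q$. For a shift $h=h(u)\in\Z^{\Cc}$, which may depend on $u$, define
\[
\Ec(h)=\E\norm{f(u,q+h(u))-f(u,q)}^2 .
\]
Suppose that $h(u)$ is a sum of $k$ vectors $\partial_\beta$. Then $q+h(u)$ leaves $\{0,\dots,B-1\}^{\Cc}$ with probability at most $2k/B$. By \eqref{gauss} and \eqref{B}, this event contributes at most $k/T$ to $\Ec(h)$. So in the two cases of Lemma \ref{cheap} we have, respectively,
\begin{equation}\label{energy}
\Ec(h)\le3k\qquad\text{and}\qquad\Ec(h)\le3k/T_j .
\end{equation}

Complexify the target of $f$. For $\xi\in(B^{-1}\Z/\Z)^{\Cc}$, let
\[
\hat f(u,\xi)=\E_q\big[f(u,q)e^{-2\pi\mathrm i\langle\xi,q\rangle}\big],\qquad \nu(\xi)=\E_u\norm{\hat f(u,\xi)}^2 .
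\]
Parseval's identity, applied for each fixed $u$, gives $\sum_\xi\nu(\xi)=R^2/2$ and
\begin{equation}\label{parseval}
\Ec(h)=\sum_\xi\E_u\Big[\big|1-e^{2\pi\mathrm i\langle\xi,h(u)\rangle}\big|^2\,\norm{\hat f(u,\xi)}^2\Big].
\end{equation}
We shall use the bounds $4|x|_1\le|1-e^{2\pi\mathrm ix}|\le2\pi|x|_1$.

For a block $\beta$ of level $j$, let $x_\beta(\xi)\in(-\frac12,\frac12]$ represent $\langle\xi,\partial_\beta\rangle$ modulo $1$, and put
\[
\Lambda(\beta)=\frac1{T_j}\sum_\xi\omega\big(T_jx_\beta(\xi)\big)\,\nu(\xi).
\]
Let $\Lambda_j$ be the maximum of $\Lambda(\beta)$ over the blocks of level $j$.

\begin{lem}\label{recursion}
We have $\Lambda_0\le CJ$, and $\frac75\Lambda_{j+1}\le4\Lambda_j+2$ for $0\le j<J$.
\end{lem}

\begin{proof}
Let $L=T_0\kappa^{50}$. If $|x|<1/L$, then $\omega(T_0x)=0$. If $1/L\le|x|\le1/2$, then
\[
\sum_{k=1}^L\frac{|1-e^{2\pi\mathrm ikx}|^2}{k^2}\ge16x^2\Big\lfloor\frac1{2|x|}\Big\rfloor\ge|x|\ge\frac{\omega(T_0x)}{T_0}.
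\]
By \eqref{parseval} and \eqref{energy}, a block $\beta$ of level $0$ therefore satisfies
\[
\Lambda(\beta)\le\sum_{k=1}^L\frac{\Ec(k\partial_\beta)}{k^2}\le3(1+\log L)\le CJ .
\]

Now let $\beta$ have level $j+1$. Write $u=(v,u')$, where $v_i=u_{\beta,i}$ and $u'$ collects all the other switches. For each $\xi$ with $\nu(\xi)>0$, apply Lemma \ref{oneblock} with
\[
P=T_j,\qquad t=T_jx_\beta(\xi),\qquad y_{i,e}=T_jx_{\beta(i,e)}(\xi),\qquad \psi(v)=\frac{\hat f((v,\cdot),\xi)}{\sqrt{\nu(\xi)}} .
\]
Here $\psi(v)$ is viewed as a square-integrable function of the uniform variable $u'$. The required congruences follow from \eqref{column}. Multiply \eqref{key} by $\nu(\xi)/T_j$ and sum over $\xi$. Since $\kappa T_j=T_{j+1}$, the left side becomes $\frac75\Lambda(\beta)$. We bound the three terms on the right.

The first term becomes $\frac1N\sum_{i,e}\Lambda(\beta(i,e))\le4\Lambda_j$.

By Parseval's identity, the second term becomes $\frac\eps{NT_j}\sum_i\E\norm{f-\E_if}^2$. The quantity $\E\norm{f-\E_if}^2$ is half the mean squared change in $f$ when $v_i$ is resampled. It is at most $T_j/\eps$ by \eqref{flip}. So the second term is at most $1$.

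For the third term, put $h_i(u)=\partial_{\beta(i,v_i)}$. These vectors belong to $N$ distinct shorted blocks of level $j$. By \eqref{parseval} and \eqref{energy}, the third term is at most
\[
\frac{T_j}{16N}\Big(\sum_i\Ec(h_i)+\Ec\Big(\sum_ih_i\Big)\Big)\le\frac{T_j}{16N}\cdot\frac{6N}{T_j}\le1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}(c)]
Lemma \ref{recursion} gives $\Lambda_{j+1}+1\le\frac{20}7(\Lambda_j+1)$. Hence
\[
T\Lambda_J\le CJ\,(20/7)^J\,T=CJ\,(20/21)^JR^2 .
\]
By \eqref{parseval} and \eqref{w2},
\[
\Ec(T\partial_Q)\le4\pi^2\sum_\xi\min\big(T|x_Q(\xi)|,1\big)^2\nu(\xi)
\le4\pi^2\big(50\,T\Lambda_J+\kappa^{-100}R^2\big)\le CJ\Big(\frac{20}{21}\Big)^JR^2 .
\]
Outside an event of probability at most $2T/B\le R^{-2}$, we have $f(u,q+T\partial_Q)=\tilde F(X+\sigma)$. Using \eqref{gauss} and $R^2\ge3^J$, we obtain
\[
\E\Big[\min\big(\norm{F(X+\sigma)-F(X)},R\big)^2\Big]\le2\,\Ec(T\partial_Q)+1\le CJ\Big(\frac{20}{21}\Big)^JR^2 .
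\]
Since $\log(21/20)>1/25$, this is at most $\eta^2R^2$ for large $J$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Embeddings into other normed spaces}

We first weaken the Lipschitz hypothesis in Proposition \ref{core}(c) to a condition at a single scale. The tool is the following classical theorem.

\begin{theor}[Kirszbraun \cite{Kir}]\label{kirszbraun}
A Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with no increase in its Lipschitz constant.
\end{theor}

\begin{lem}\label{coarse}
In the setting of Proposition \ref{core}, put $r=\eta R$ and let $\rho>0$. Let $G$ map the $n_J$-point clouds contained in $Q$ into a Hilbert space. Suppose that $\norm{G(Y)-G(Y')}\le\rho$ whenever $\dis(Y,Y')\le r$. Then
\[
\E\min\big(\norm{G(X+\sigma)-G(X)},\ \rho/\eta\big)\le8\rho .
\]
\end{lem}

\begin{proof}
View $G$ as an invariant map on the convex set $Q^{n_J}$. Subdividing segments gives $\norm{G(x)-G(y)}\le\rho\lceil\norm{x-y}/r\rceil$. So $G$ is $(2\rho/r)$-Lipschitz on a maximal $r$-separated subset of $Q^{n_J}$. Extend this restriction to $(\R^2)^{n_J}$ by Theorem \ref{kirszbraun}. The extension is within $3\rho$ of $G$ on $Q^{n_J}$. Its average $F$ over all permutations is invariant, is $(2\rho/r)$-Lipschitz, and is still within $3\rho$ of $G$.

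Proposition \ref{core}(c), applied to $rF/(2\rho)$, gives
\[
\E\min\big(\norm{F(X+\sigma)-F(X)},\,2\rho/\eta\big)\le2\rho .
\]
Replacing $F$ by $G$ adds at most $6\rho$.
\end{proof}

Homeomorphisms of unit balls are a standard way to transfer Hilbertian inequalities to other spaces; see for instance \cite{Oz}. We apply this device to the increments of the embedding.

\begin{proof}[Proof of Theorem \ref{banach}]
Let $\Psi:\A_n\to\Bc$ have Lipschitz bounds $a\le b$, normalized so that $b=1$. Put $K=\lfloor\eta^{-2\alpha^2/3}\rfloor$, so that $1\le K\le2^J$. By \eqref{choice},
\[
Z_k=(n-n_J)\delta_{p_-}+k\sigma
\]
is a multiset for $0\le k\le K$. For $0\le k<K$, define a $2$-Lipschitz map on $\A_{n_J}$ by
\[
g_k(Y)=\Psi(Y+Z_{k+1})-\Psi(Y+Z_k).
\]
Parts (a) and (b) of Proposition \ref{core} give
\begin{equation}\label{gk}
aR\le\norm{g_k(X)}\le2R,\qquad \norm[\Big]{\sum_{k<K}g_k(X)}\le\sqrt{2K}\,R .
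\end{equation}

Let $\Pi$ be the radial retraction of $\Bc$ onto its unit ball, which is $2$-Lipschitz. The map $G_k=m\circ\Pi\circ\frac{g_k}{2R}$ satisfies the hypothesis of Lemma \ref{coarse} with $\rho=A(2\eta)^\alpha$. Its range has diameter at most $A2^\alpha\le\rho/\eta$. Hence
\[
\E\norm{G_k(X+\sigma)-G_k(X)}\le8\rho .
\]
For $k<K-1$ we have $g_k(X+\sigma)=g_{k+1}(X)$. By \eqref{gk}, $\Pi$ fixes both $g_k(X)/(2R)$ and $g_{k+1}(X)/(2R)$. So \eqref{holder} and Jensen's inequality give
\[
\E\norm{g_{k+1}(X)-g_k(X)}\le2RA(8\rho)^\alpha\le C_A\,\eta^{\alpha^2}R .
\]
Therefore
\[
KaR\le K\,\E\norm{g_0(X)}\le\sqrt{2K}\,R+\sum_{k<K}\E\norm{g_k(X)-g_0(X)}\le\sqrt{2K}\,R+C_AK^2\eta^{\alpha^2}R .
\]
By the choice of $K$, this yields $a\le C_A\eta^{\alpha^2/3}$. The theorem follows from \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lp}]
The Mazur map $x\mapsto x|x|^{p/2-1}$ sends the unit ball of $L_p$ onto that of $L_2$. It is H\"older with exponent $\min(1,p/2)$, and its inverse is H\"older with exponent $\min(1,2/p)$ \cite[Section 9.1]{BL}. Ricard \cite{Ri} proved the same estimates for noncommutative $L_p$ spaces, which include the Schatten classes. So \eqref{holder} holds with $\alpha=\min(p/2,2/p)$ and a constant $A$ that depends only on $p$.
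\end{proof}

\section{Randomized representations}

We turn a short sketch into a map to which Lemma \ref{coarse} applies. This is the direct sum argument of Andoni, Jayram and P\u{a}tra\c{s}cu \cite{AJP}, used as in \cite{AKR}. We include the details.

\begin{proof}[Proof of Theorem \ref{sketch}]
By \eqref{choice}, it suffices to show that $150D\sqrt s>1/\eta$. Assume the contrary. Then $s\le2^J$, so $k=2500s$ satisfies $kn_J\le n$. Put $r=\eta R$. After rescaling the plane, the sketch distinguishes distances at most $3r\sqrt k$ from distances at least $R$, because $3r\sqrt k\,D\le R$.

Choose a finite set $\Nc$ of $n_J$-point clouds in $Q$ that contains all values of $X$ and of $X+\sigma$, and such that every $n_J$-point cloud in $Q$ is within $r$ of $\Nc$. Call a pair in $\Nc$ \emph{close} if its distance is at most $3r$, and \emph{remote} if its distance is at least $R$.

Encode $(Y_1,\dots,Y_k)\in\Nc^k$ as a cloud of $n$ points. To do so, place the $Y_i$ in $k$ fixed translates of $Q$, and put the remaining points at one more fixed location. If these $k+1$ places are far enough apart, optimal matchings respect them. The squared distance between two encoded tuples is then $\sum_i\dis(Y_i,Y_i')^2$. Only these finitely many inputs will be used, so we may assume that $(\Phi,\Delta)$ takes finitely many values.

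Fix a probability distribution $\mu$ on close pairs. Draw independently $k$ pairs $(Y_i^0,Y_i^1)$ from $\mu$, uniform bits $\zeta_1,\dots,\zeta_k$, and the sketch. Let $\Theta$ consist of the pairs and the sketch, and let $S=\Phi(Y_1^{\zeta_1},\dots,Y_k^{\zeta_k})$.

For $Y\in\Nc$, let $P_{i,\Theta}(Y)$ be the law of the sketch value, given $\Theta$, when the $i$th entry of this tuple is replaced by $Y$. This law does not depend on the $i$th pair. Define $G(Y)$ to be the $\ell_2$-valued function
\[
(i,\Theta)\mapsto\sqrt{P_{i,\Theta}(Y)},
\]
viewed as an element of $L_2$, with $i$ uniform in $[k]$.

\emph{Remote pairs.} Let $(Y,Y')$ be remote. Take as a reference the tuple with $Y$ in position $i$ and $Y_l^0$ in every other position $l$. The random tuple with $Y$ in position $i$ is within $3r\sqrt k$ of the reference. The random tuple with $Y'$ in position $i$ is at distance at least $R$ from it. The guarantee on $\Delta$ shows that the total variation distance between $P_{i,\Theta}(Y)$ and $P_{i,\Theta}(Y')$ has mean at least $1/3$. The total variation distance between two laws $P,P'$ is at most $\norm{\sqrt P-\sqrt{P'}}_2$. Hence $\norm{G(Y)-G(Y')}\ge1/3$.

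\emph{Close pairs.} Relative entropy satisfies $\mathrm{KL}(P\,\|\,P')\ge\norm{\sqrt P-\sqrt{P'}}_2^2$. So if a uniform bit selects one of two laws $P,P'$, its mutual information with a sample from the selected law is at least $\frac14\norm{\sqrt P-\sqrt{P'}}_2^2$. The bits $\zeta_i$ are independent given $\Theta$, so the sum of the mutual informations $I(S;\zeta_i\mid\Theta)$ is at most the entropy of $S$. Therefore
\[
\E_{(Y,Y')\sim\mu}\norm{G(Y)-G(Y')}^2\le\frac4k\sum_{i=1}^kI(S;\zeta_i\mid\Theta)\le\frac{4s}k=\frac1{625}.
\]

Consider the matrices of squared Hilbertian distances on $\Nc$ whose entries are at most $2$, and at least $1/9$ on remote pairs. They form a compact convex set. For every $\mu$ we have found a matrix in this set whose $\mu$-average is at most $1/625$. By the minimax theorem, there is a single map $G$ on $\Nc$ that sends all remote pairs to distance at least $1/3$ and all close pairs to distance at most $1/25$.

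Extend $G$ to all $n_J$-point clouds in $Q$ by using a nearest member of $\Nc$. Lemma \ref{coarse} applies with $\rho=1/25$. The pair $(X,X+\sigma)$ is always remote, and $\rho/\eta\ge1/3$ for large $n$. We conclude that $1/3\le8/25$, a contradiction.
\end{proof}

\end{document}
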